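\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\B{\mathcal B}
\def\K{\mathcal K}
\def\T{\mathcal T}
\def\cont{\mathfrak c}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Bounded cohomology relative to arbitrary subgroups]{Bounded Cohomology of Acylindrically Hyperbolic Groups Relative to Arbitrary Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

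\begin{abstract}
Let $G$ be an acylindrically hyperbolic group, for instance a non-elementary group acting properly with a contracting element, and let $K(G)$ be its maximal finite normal subgroup. We prove that for every subgroup $H$ and every $n\ge 3$, the relative bounded cohomology $H^n_b(G,H;\R)$ is infinite-dimensional unless $HK(G)=G$, in which case it vanishes. We also prove that restriction to a normal subgroup $N$ is injective on $H^n_b(G;\R)$ if and only if $G/N$ is amenable. Both statements fail in degree two. Thus two questions of Huangfu and Wan have negative answers as posed, and positive answers in every higher degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{(Relative) bounded cohomology}
Bounded cohomology vanishes for amenable groups \cite{Gro82} and tends to be very large in negative curvature. The natural setting for the second phenomenon is that of \textit{acylindrically hyperbolic} groups, which are the groups admitting a non-elementary acylindrical action on a hyperbolic space \cite{Osi16}. A group which is not virtually cyclic and acts properly on a geodesic space with a contracting element is of this kind \cite{Sis18}. Such groups have infinite-dimensional real bounded cohomology in degree two \cite{Bro81,EF97,BF02,HO13} and in degree three \cite{Som97a,FPS15}.

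The bounded cohomology of $G$ relative to subgroups $H_1,\dots,H_k$ measures how far restriction is from being an isomorphism. It fits into an exact sequence
\begin{equation}\label{Equ: LES}
H^{n-1}_b(G)\to\bigoplus_i H^{n-1}_b(H_i)\to H^n_b(G,\{H_i\})\to H^n_b(G)\to\bigoplus_i H^n_b(H_i).
\end{equation}
Here and below, omitted coefficients are real. The relative group has been shown to be infinite-dimensional for the following subgroups:
\begin{enumerate}
\item finitely generated subgroups of infinite index in free groups, in degree two \cite{PR15};
\item non-degenerate hyperbolically embedded families in finitely generated groups, in degree three \cite{FPS15};
\item Morse subgroups of infinite index, and normal closures of suitable powers of a contracting element, in degree two \cite{HW24}.
\end{enumerate}
In each case the subgroups are small, and the cocycles are built in a part of $G$ which they avoid. Huangfu and Wan ask how far smallness can be relaxed. Does $H^2_b(G,H)$ remain infinite-dimensional if $H$ has a proper limit set \cite[Question 1.5]{HW24}, or if $H$ is normal with non-amenable quotient \cite[Question 1.8]{HW24}?

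\subsection{Arbitrary subgroups}
Our main result is that from degree three on, no smallness is needed. We write $K(G)$ for the maximal finite normal subgroup of $G$ and $\cont$ for the cardinality of the continuum.

\begin{theorem}\label{MainThm}
Let $G$ be an acylindrically hyperbolic group, and let $H_1,\dots,H_k$ be any subgroups with $H_iK(G)\ne G$ for all $i$. Then
\[
\dim H^n_b(G,\{H_i\}_{i=1}^k;\R)\ge\cont\qquad\text{for every } n\ge3 .
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item If $HK(G)=G$, then restriction to $H$ is an isomorphism and $H^*_b(G,H)=0$. So the theorem decides the vanishing of $H^n_b(G,H)$ for all $H$ and all $n\ge 3$. If $G$ is torsion-free, it applies to every proper subgroup.
\item We define the relative groups by the mapping cone of restriction, so that \eqref{Equ: LES} is exact; compare \cite{Fra18}. For one subgroup this agrees with the definition in \cite{HW24} by cochains vanishing on the subgroup.
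\item For the trivial subgroup and $n\ge4$, the theorem contains the non-vanishing of $H^n_b$ for free groups, a question recorded in \cite{FFPS19,Heu20}. That absolute statement is an input to our argument, and we prove it in Section \ref{Sec: Degree}. The results we put forward are the relative ones.
\end{enumerate}
\end{remark}

By Gromov's mapping theorem, an epimorphism with amenable kernel induces an isomorphism in bounded cohomology. Moraschini and Raptis \cite{MR23} proved a converse which uses all dual coefficient modules. For acylindrically hyperbolic groups, Theorem \ref{MainThm} gives a converse which uses only real coefficients and two degrees.

\begin{corollary}\label{MainCor}
Let $G$ be acylindrically hyperbolic with $K(G)=1$. Let $\varphi:\Gamma\to G$ be a homomorphism such that $\varphi^*$ is surjective on $H^2_b$ and injective on $H^3_b$. Then $\varphi$ is surjective. If $\Gamma$ is also acylindrically hyperbolic with $K(\Gamma)=1$, then $\varphi$ is an isomorphism.
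\end{corollary}

By \eqref{Equ: LES}, relative classes come either from the kernel or from the cokernel of restriction. For normal subgroups we determine exactly when there is a kernel. A subgroup $H$ is \textit{co-amenable} if $G/H$ has a $G$-invariant mean. Restriction to such a subgroup is always injective \cite{MP03}.

\begin{theorem}\label{NormalThm}
Let $G$ be acylindrically hyperbolic and $n\ge3$. Suppose that $H\le G$ is normal, or contains an infinite normal subgroup of $G$. Then $H^n_b(G;\R)\to H^n_b(H;\R)$ is injective if and only if $H$ is co-amenable. Otherwise its kernel has dimension at least $\cont$.
\end{theorem}

For example, write a group as $Q=F/N$ with $F$ non-abelian free. Then $Q$ is amenable if and only if $H^3_b(F;\R)\to H^3_b(N;\R)$ is injective. The real bounded cohomology of $Q$ itself does not detect amenability \cite{Mon22}.

The bound $n\ge3$ is sharp in both theorems. The following examples, assembled from \cite{MP03,Mon22}, answer the two questions of \cite{HW24} negatively.

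\begin{proposition}\label{Prop: DegreeTwo}
The free group $F_3$ has a subgroup $H$ with proper limit set and a normal subgroup $N$ with non-amenable quotient such that $H^2_b(F_3,H)=H^2_b(F_3,N)=0$.
\end{proposition}

\subsection{Sketch of proof}
Put $X=\bigsqcup_i G/H_i$ and $m=n-1$. We have to produce classes in $H^m_b(G;\ell^\infty(X)/\R)$. By a theorem of Frigerio--Pozzetti--Sisto, it suffices to do so on a hyperbolically embedded free subgroup. If a non-abelian subgroup of it fixes two points of $X$, we reduce to the absolute case.

The main difficulty is the opposite situation. The stabilizers are then almost malnormal, but they may still meet every non-abelian subgroup. We assume that the cohomology vanishes and draw two incompatible conclusions about the Schreier graph of $X$ over a large finite alphabet $B$.
\begin{itemize}
\item Surjectivity of restriction in degree $m$ forces dense subgraphs to have size polynomial in $|B|$. Otherwise we could lift one chain to the graph in two ways which read almost the same words.
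\item Injectivity of restriction in degree $m+1$ forces a dense subgraph to exist over every labelling of a certain graph of large girth.
\end{itemize}
The first conclusion gives a small set which meets all dense subgraphs. A spectral estimate shows that a random labelling almost avoids this set, and this contradicts the second conclusion.

For Theorem \ref{NormalThm}, we show that volume classes of a fibered hyperbolic $3$-manifold vanish over non-amenable sets. We then move them to higher degrees by an operation which is natural in the coefficients.

\subsection*{Structure of the paper}
Section \ref{Sec: Prelim} collects background and constructs free subgroups with prescribed generators. Section \ref{Sec: Degree} constructs the operation which raises the degree. Section \ref{Sec: Sets} treats free groups acting on sets and is the core of the paper. Theorem \ref{MainThm} and Corollary \ref{MainCor} are proved in Section \ref{Sec: Main}, and Theorem \ref{NormalThm} and Proposition \ref{Prop: DegreeTwo} in Section \ref{Sec: Normal}.

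\section{Preliminaries}\label{Sec: Prelim}

\subsection{(Relative) bounded cohomology}
We refer to \cite{Fri17,Mon01} for background. Cochains on groups are homogeneous, alternating, equivariant and bounded. We use the supremum norm on cochains and the $\ell^1$-norm on finite chains.

For a non-empty $G$-set $X$, put $V_X=\ell^\infty(X)/\R$. Let $\res^n_X:H^n_b(G)\to H^n_b(G;\ell^\infty(X))$ be induced by the inclusion of the constants, and let $\K^n(G,X)$ be its kernel. The long exact coefficient sequence gives
\begin{equation}\label{Equ: Coeff}
0\to\coker\res^{n-1}_X\to H^{n-1}_b(G;V_X)\to\K^n(G,X)\to0 .
\end{equation}
If $X=\bigsqcup_iG/H_i$, the Eckmann--Shapiro lemma identifies $\res_X$ with restriction to the $H_i$. Comparing with \eqref{Equ: LES}, we get
\begin{equation}\label{Equ: Dim}
\dim H^n_b(G,\{H_i\})=\dim H^{n-1}_b(G;V_X).
\end{equation}

\begin{theorem}[{\cite[Corollary 2]{FPS15}, after \cite{HO13}}]\label{Thm: FPS}
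Let $\{F_i\}$ be a finite hyperbolically embedded family of free subgroups of $G$, and let $V$ be a normed $G$-module. Then $H^m_b(G;V)\to\bigoplus_iH^m_b(F_i;V)$ is surjective for $m\ge2$.
\end{theorem}

The cited result concerns classes which vanish in ordinary cohomology. For free groups and $m\ge2$, all classes do. Taking $V=V_X$ and using \eqref{Equ: Coeff}, we obtain:

\begin{corollary}\label{Cor: KernelExt}
In this situation $\K^n(G,X)\to\bigoplus_i\K^n(F_i,X)$ is surjective for $n\ge3$.
\end{corollary}

\subsection{Aligned simplices and marked paths}
Let $F(A)$ be the free group on $A$. A simplex of $F(A)$ is \textit{aligned} if its vertices lie on a geodesic segment of the Cayley tree. The smallest such segment is its \textit{hull}. Bucher and Monod \cite{BM19} construct a bounded equivariant retraction from alternating chains onto aligned chains. Hence cochains defined only on aligned simplices compute $H^*_b(F(A);V)$ for every Banach module $V$.

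A \textit{marked path} of dimension $k$ in a directed graph is a directed path with $k+1$ marked positions, which include both ends. Its $i$-th face is obtained by removing the $i$-th mark and trimming the path if necessary. A \textit{marked word} over $A$ is a marked path in the directed rose on $A$. It represents an aligned simplex up to translation, so real cochains of $F(A)$ can be evaluated on it. In the same way, marked reduced words in $A^{\pm1}$ represent all aligned simplices, with their vertices listed along the hull.

\begin{lemma}\label{Lem: Ordered}
If a real cocycle $\omega$ on $F(A)$ has a bounded primitive on marked reduced words in $A^{\pm1}$, then $[\omega]=0$.
\end{lemma}
\begin{proof}
Reversing the order of the vertices, with the sign of that permutation, is a chain map which preserves $\omega$. Averaging the primitive with its reverse gives an alternating primitive on aligned simplices.
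\end{proof}

\subsection{Schottky subgroups}
Let $G$ be acylindrically hyperbolic. Fix a hyperbolic Cayley graph on which it acts acylindrically and non-elementarily \cite[Theorem 1.2]{Osi16}. Each loxodromic element $h$ lies in a unique maximal virtually cyclic subgroup $E(h)$. This subgroup is almost malnormal, and its cosets are uniform quasi-geodesics with uniformly bounded projections to each other \cite[\S6.1]{DGO17}.

We call a subgroup \textit{Schottky} if it is free of finite rank at least two, hyperbolically embedded, and all its non-trivial elements are loxodromic. We call $L\le G$ \textit{rich} if it contains a loxodromic element $h$ such that $E(h)$ is cyclic and $L\not\le E(h)$. There are two sources of rich subgroups.
\begin{itemize}
\item A non-abelian subgroup of a Schottky group is rich, because hyperbolically embedded subgroups are almost malnormal \cite[Proposition 4.33]{DGO17}.
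\item If $K(G)=1$, every non-trivial normal subgroup is rich. It is non-elementary \cite[Lemma 7.1]{Osi16}, and the maximal finite subgroup which it normalizes is normal in $G$, hence trivial. So \cite[Lemmas 5.5 and 5.6]{Hul16} apply.
\end{itemize}
The next lemma is a small cancellation argument in the style of \cite{DGO17,Hul16}. Free subgroups with prescribed image in a quotient are also used in \cite{NS26}.

\begin{lemma}\label{Lem: Schottky}
Let $L$ be rich and $g_1,\dots,g_r\in G$, with $r\ge2$. Then there are $f_i\in Lg_iL$ which freely generate a Schottky subgroup.
\end{lemma}
\begin{proof}
Take $h\in L$ as in the definition, put $E=E(h)$ and choose $c\in L\setminus E$. We call the cosets $gE$ \textit{lines}. Replacing $g_i$ by $cg_i$ if necessary, assume that $g_i\notin E$. For a large integer $M$, put
\[
f_i=h^{iM}\,g_i\,h^{(2r+i)M}\,c\,h^{iM},\qquad F=\langle f_1,\dots,f_r\rangle .
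\]
After merging adjacent powers of $h$, a reduced word in the $f_i^{\pm1}$ labels a path made of \textit{long segments} $h^{jM}$, $j\ne0$, separated by connectors $g_i^{\pm1}$ and $c^{\pm1}$. The exponent $\pm(2r+i)M$ occurs only in the middle of $f_i^{\pm1}$. Consecutive long segments lie on distinct lines, so backtracking is bounded independently of $M$. For large $M$, the local-to-global principle shows that these paths are quasi-geodesics with constants independent of $M$. Hence $F$ is free on the $f_i$ and its orbit map is a quasi-isometric embedding.

By \cite[Theorem 4.42]{DGO17}, it remains to check geometric separation: if the $\epsilon$-neighborhoods of $F$ and $gF$ have an intersection of large enough diameter, then $g\in F$. In this situation a path $p$ as above between points of $F$ fellow travels a path $p'$ between points of $gF$ for a long time. Away from the ends, the fellow travel constant is independent of $M$ and $\epsilon$.

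If $M$ is large, each long segment in this part of either path runs beside a long segment of the other for so long that they lie on the same line. So $p$ and $p'$ visit the same sequence of lines there. The ends of a long segment are uniformly close to the projections of the preceding and following lines. Therefore corresponding exponents differ by a bounded amount. Being multiples of $M$, they are equal.

Choose a segment with exponent $\pm(2r+i)M$. After reversing both paths if necessary, both read $f_i$ there, starting at $f\in F$ and at $gf'\in gF$ respectively. Then $f^{-1}gf'$ preserves the two distinct lines $E$ and $h^{iM}g_iE$. As $E$ is torsion-free and almost malnormal, $f^{-1}gf'=1$. Thus $g\in F$.
\end{proof}

\section{Raising the degree}\label{Sec: Degree}

Let $F=F(A)$ with $A$ finite, and put $E=A\cup A^{-1}$. Let $\hat F$ be the free group on the symbols $o_{e,u}$ and $c_{e,u}$, where $e\in E$ and $u\in\Z/2$. Define $\pi:\hat F\to F$ by $\pi(o_{e,u})=e$ and $\pi(c_{e,u})=e^{-1}$. Let $\iota_0,\iota_1:F\to F*F$ be the inclusions of the two factors. We regard $F$-modules as $\hat F$-modules through $\pi$, and as $F*F$-modules through the fold map $F*F\to F$.

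\begin{proposition}\label{Prop: StepUp}
For $n\ge2$ and every Banach $F$-module $V$, there is a linear map
\[
\mathcal S:H^n_b(F*F;V)\to H^{n+1}_b(\hat F;V)
\]
which is natural in $V$. For $V=\R$, if $\mathcal S\alpha=0$, then $\iota_0^*\alpha=\iota_1^*\alpha$.
\end{proposition}

We read $o_{e,u}$ and $c_{e,v}$ as an opening and a closing bracket. Together they carry the bit $u+v$, while either one alone reveals nothing about it.

\subsection{The forest of brackets}
The \textit{balanced} words form the smallest set of positive words which contains the empty word and is closed under concatenation and under $w\mapsto o_{e,u}wc_{e,v}$. They lie in $\ker\pi$. A \textit{bracket} of type $e$ is a directed segment of the Cayley tree of $\hat F$ which reads $o_{e,u}wc_{e,v}$ with $w$ balanced. Its \textit{label} is $\iota_{u+v}(e)\in F*F$. A bracket \textit{surrounds} its interior vertices. Within a geodesic segment, two distinct brackets either share no edge, or are nested and have no common endpoint.

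Given a segment $I$, identify the two endpoints of each bracket contained in $I$, and write $[y]$ for the class of a vertex $y$. Equivalent vertices are surrounded by the same brackets. The vertices whose smallest surrounding bracket is $J$ form one class. Draw an edge from the class of the endpoints of $J$ to this class, and give it the label of $J$. The result is a rooted forest $\Phi(I)$. Let $r_I(y)$ be the root of the tree containing $[y]$. An inclusion $I\subset I'$ induces a label-preserving map $\Phi(I)\to\Phi(I')$, which we suppress from the notation.

Let $D_k(I)$ be the space of alternating $k$-chains spanned by tuples of vertices lying in a single tree of $\Phi(I)$. For a vertex $v$, let $\lambda(v)\in F*F$ be the product of the labels from the root to $v$. The map $\pi$ is constant on classes. For a $V$-valued cochain $\omega$ on $F*F$ and a tuple in the tree with root $r$, put
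\[
\omega^\sharp(v_0,\dots,v_k)=\pi(r)\cdot\omega(\lambda(v_0),\dots,\lambda(v_k)).
\]
The fold map sends $\lambda(v)$ to $\pi(r)^{-1}\pi(v)$. Hence $\omega^\sharp$ is compatible with inclusions of segments. It is $\hat F$-equivariant, and $(\delta\omega)^\sharp=\delta\omega^\sharp$.

\begin{lemma}\label{Lem: R}
To each aligned $k$-simplex $\sigma$ of $\hat F$ with $k\ge2$ and hull $I$, one can assign $R\sigma\in D_{k-1}(I)$ such that $R$ is alternating, equivariant and bounded in each degree, and $\partial R\sigma=R\partial\sigma$ for $k\ge3$.
\end{lemma}
\begin{proof}
For $y$ between $x$ and $z$, put
\[
R(x,y,z)=\epsilon_y\,\bigl(r_{[x,z]}(y),[y]\bigr).
\]
Here $\epsilon_y$ is $1$ or $-1$ according as the brackets surrounding $y$ are directed from $x$ to $z$ or from $z$ to $x$. If there are none, the term is zero. This is alternating under reversal. For four vertices $x,y,z,t$ in this order,
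\[
\partial R\partial(x,y,z,t)=\epsilon_z\bigl(r_{[x,t]}(z)-r_{[y,t]}(z)\bigr)-\epsilon_y\bigl(r_{[x,t]}(y)-r_{[x,z]}(y)\bigr).
\]
If no bracket in $[x,t]$ surrounds both $y$ and $z$, both differences vanish. Otherwise let $J$ be the smallest one which does. Then $\epsilon_y=\epsilon_z$ and $r_{[x,t]}(y)=r_{[x,t]}(z)$. Moreover $r_{[y,t]}(z)$ and $r_{[x,z]}(y)$ both map to the terminal vertex of the edge of $J$. So the expression vanishes in all cases.

For $k\ge3$, it follows inductively that $R\partial\sigma$ is a cycle of positive degree in $D_*(I)$. Define $R\sigma$ by coning it to the roots of $\Phi(I)$. Then $\partial R\sigma=R\partial\sigma$ and $\|R\sigma\|\le\|R\partial\sigma\|$.
\end{proof}

Set $\mathcal S\omega=\omega^\sharp\circ R$. By Lemma \ref{Lem: R}, this commutes with $\delta$ on cochains of positive degree. It therefore induces the map $\mathcal S$ for $n\ge2$, naturally in $V$.

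\subsection{Proof of Proposition \ref{Prop: StepUp}}
Let $\omega$ be a real $n$-cocycle, and suppose that $\mathcal S\omega=\delta\eta$ on aligned simplices, with $\eta$ bounded. We construct a primitive of $\iota_0^*\omega-\iota_1^*\omega$.

Fix an integer $B\ge1$. Define random balanced words $W_h$ as follows. The word $W_0$ is empty. The word $W_h$ is a concatenation, in a fixed order, of $B$ words $o_{e,u}W_{h-1}c_{e,v}$ for each $e\in E$. All copies of $W_{h-1}$ and all bits are independent, and the bits are uniform. We read $W_h$ along a segment $[a_0,b_0]$.

Let $\sigma$ be a reduced word $e_1\cdots e_\ell$ with marks $0=l_0<\dots<l_k=\ell$. Let $h>\ell$ and $j\in\Z/2$. Choose brackets $J_1\supset\dots\supset J_\ell$, where $J_l$ is uniform among the $B$ outermost brackets of type $e_l$ inside $J_{l-1}$, or inside $[a_0,b_0]$ if $l=1$. Condition the bits on $u+v=j$ for each $J_l$, and denote the resulting expectation by $\E_j$.

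Let $[a_l,b_l]$ be $J_l$ without its first and last edges, and put $v_l=[a_l]=[b_l]$. The vertices $a_0,\dots,a_\ell,b_\ell,\dots,b_0$ appear in this order, and $\lambda(v_l)=\iota_j(e_1\cdots e_l)$. Consider the prism
\[
P\sigma=\sum_{i=0}^k(-1)^i(a_{l_0},\dots,a_{l_i},b_{l_i},\dots,b_{l_k}).
\]
Writing $P_i$ for the prism over the $i$-th face, formed with the same points, we have
\begin{equation}\label{Equ: Prism}
\partial P\sigma=(b_{l_0},\dots,b_{l_k})-(a_{l_0},\dots,a_{l_k})-\sum_{i}(-1)^iP_i .
\end{equation}

\begin{claim}
$RP\sigma=(-1)^k(v_{l_0},\dots,v_{l_k})$ for $k\ge1$, and likewise for the prisms over faces.
\end{claim}
\begin{proof}[Proof of Claim]
The brackets surrounding $a_l$ or $b_l$ are $J_1,\dots,J_l$. None of them lies in $[a_0,a_\ell]$ or in $[b_\ell,b_0]$. So $R$ vanishes on simplices whose vertices are all $a$'s or all $b$'s. Next, $J_l\subset[a_p,b_q]$ if and only if $l>\max(p,q)$. So the root of $a_l$ or $b_l$ in $\Phi([a_p,b_q])$ is $v_l$ or $v_{\max(p,q)}$. By the construction of $R$, the chain $RP\sigma$ therefore involves only $v_{l_0},\dots,v_{l_k}$. It is thus a multiple of $(v_{l_0},\dots,v_{l_k})$.

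For $k=1$ we have $R(a_{l_0},b_{l_0},b_{l_1})=-(v_{l_0},v_{l_1})$ and $R(a_{l_0},a_{l_1},b_{l_1})=0$. For $k\ge2$, applying $R$ to \eqref{Equ: Prism} shows that the coefficient changes sign at each step.
\end{proof}

For $\tau$ of dimension $n-1$, put $\zeta_{h,B}(\tau)=(\E_0-\E_1)\,\eta(P\tau)$. Then $|\zeta_{h,B}|\le2n\|\eta\|$. For $\sigma$ of dimension $n$, the Claim gives
\[
(-1)^n(\iota_0^*\omega-\iota_1^*\omega)(\sigma)=(\E_0-\E_1)\,\eta(\partial P\sigma).
\]
We evaluate the right side using \eqref{Equ: Prism}, writing $d_i\sigma$ for the faces.
\begin{itemize}
\item The segment $[a_0,a_\ell]$ contains no closing letter of any $J_l$, so the law of its word does not depend on $j$. The same holds for $[b_\ell,b_0]$, which contains no opening letter of any $J_l$. Hence the first two terms contribute zero.
\item For $0<i<n$, the prism $P_i$ contributes $\zeta_{h,B}(d_i\sigma)$.
\item The prism $P_0$ contributes $\zeta_{h-l_1,B}(d_0\sigma)$.
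\item The prism $P_n$ contributes $\zeta_{h,B}(d_n\sigma)+O(\ell\|\eta\|/\sqrt B)$. Indeed, the only difference is the conditioning on the $J_l$ with $l>l_{n-1}$. Forget these brackets one at a time, starting from the innermost. At each step the conditioned law has density $2\xi/B$ with respect to the law without that condition, where $\xi$ is binomial with parameters $(B,1/2)$. We have $\E|2\xi/B-1|\le B^{-1/2}$.
\end{itemize}
Take a Banach limit of $\zeta_{h,B}$ in $B$, and then one in $h$. Up to sign, the result is a bounded primitive of $\iota_0^*\omega-\iota_1^*\omega$ on marked reduced words. Lemma \ref{Lem: Ordered} finishes the proof. \qed

\begin{corollary}\label{Cor: AllDegrees}
Let $n\ge2$.
\begin{enumerate}
\item Some free group $F$ of finite rank has $\dim H^n_b(F)\ge\cont$.
\item There are a finite set $A$ and a real $n$-cocycle of norm one on $F(A)$ which has no bounded primitive on marked words over $A$.
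\item If $n\ge3$ and $X$ is a non-empty $F$-set, then $\dim\K^{n+1}(\hat F,X)\ge\dim\K^n(F,X)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Pulling back along the retraction of $F*F$ which kills the second factor, and then applying $\mathcal S$, embeds $H^n_b(F)$ in $H^{n+1}_b(\hat F)$. Since $\dim H^2_b(F_2)=\cont$ \cite{EF97}, this gives (1).

For (2), take a non-trivial class on some $F(A_0)$. Regard $A=A_0\cup A_0^{-1}$ as a new alphabet, pull the class back to $F(A)$, and apply Lemma \ref{Lem: Ordered}.

For (3), let $U=\K^n(F*F,X)\cap\ker\iota_1^*$. The two factors form a hyperbolically embedded family, so $\iota_0^*(U)=\K^n(F,X)$ by Corollary \ref{Cor: KernelExt}. By naturality $\mathcal S(U)\subset\K^{n+1}(\hat F,X)$. Finally $U\cap\ker\mathcal S\subset\ker\iota_0^*$.
\end{proof}

\section{Free groups acting on sets}\label{Sec: Sets}

The goal of this section is the following result.

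\begin{proposition}\label{Prop: KeyProp}
Let $F=F_0*\langle t\rangle$ be free of finite rank, with $F_0$ non-abelian. Let $X$ be a non-empty $F$-set such that $F_0$ fixes no point, and no non-abelian subgroup of $F$ fixes two points. Then $\dim H^m_b(F;V_X)\ge\cont$ for every $m\ge2$.
\end{proposition}

We write $x\cdot g=g^{-1}x$ for the associated right action.

\subsection{An infinite alphabet}

\begin{lemma}\label{Lem: Alphabet}
There are elements $b_i=u_itv_i^{-1}$, $i\in\N$, with $u_i,v_i\in F_0$, such that:
\begin{enumerate}
\item the elements of the list $u_1,v_1,u_2,v_2,\dots$ are distinct, and $p^{-1}p'$ determines the ordered pair $(p,p')$ of distinct elements of the list;
\item the $b_i$ freely generate a subgroup of $F$;
\item for every finite set $B$ of at least three of the $b_i$, the operator $M_B=\frac1{|B|}\sum_{b\in B}b$ on $\ell^2(X)$ satisfies
\begin{equation}\label{Equ: Spectral}
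\|M_B\|\le2|B|^{-1/4}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Item (2) follows from (1) by the normal form in a free product. We choose the elements inductively so that (1) holds, and so that for all $x,y\in X$ at most three indices satisfy $x\cdot b_i=y$.

Since roots in free groups are unique, (1) excludes only finitely many values of each new element. If three earlier letters $b,b',b''$ agree on $x$, then $x$ is fixed by the non-abelian group $\langle b'b^{-1},b''b^{-1}\rangle$. So each triple agrees on at most one point, and the new letter has to satisfy only finitely many conditions $x\cdot b_i\ne y$. Once $v_i$ is chosen, each such condition excludes $u_i$ from at most one coset of a point stabilizer in $F_0$. The hypotheses imply that all $F_0$-orbits are infinite. A group is not a finite union of cosets of subgroups of infinite index \cite{Neu54}, so $u_i$ can be chosen.

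For (3), split $X\times X$ into the diagonal and its complement. Stabilizers on the complement are cyclic, so the representation on it is weakly contained in the regular one. There $M_B$ has norm at most $2|B|^{-1/2}$ \cite{AO76}. For non-negative unit vectors $f,g\in\ell^2(X)$, we get
\[
\langle M_Bf,g\rangle^2\le\frac1{|B|}\sum_{b\in B}\langle bf\otimes bf,\,g\otimes g\rangle\le\frac2{\sqrt{|B|}}+\langle M_B(f^2),g^2\rangle .
\]
The matrix entries of $M_B$ are at most $3/|B|$, and $f^2,g^2$ are probability vectors. So the last term is at most $3/|B|$, and \eqref{Equ: Spectral} follows.
\end{proof}

Partition the $b_i$ into infinitely many infinite sets $\B_j$. Theorem \ref{Thm: FPS} does not apply to the subgroups $F(\B_j)$, but the method of summing projections \cite{HO13,BBFIPP14,FPS15} does.

\begin{lemma}\label{Lem: InfiniteExt}
Let $V$ be a normed $F$-module and $m\ge2$. Every uniformly bounded sequence of $V$-valued $m$-cocycles $\omega_j$ on the groups $F(\B_j)$ extends to a cocycle on $F$, which depends linearly on the sequence.
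\end{lemma}
\begin{proof}
Let $\T$ be the Bass--Serre tree with vertices $gF_0$ and an edge from $gF_0$ to $gtF_0$ for each $g\in F$. We say that this edge is attached at $g$ and at $gt$. For each coset $Y=gF(\B_j)$, the map $y\mapsto yF_0$ identifies the Cayley tree of $Y$ with a subtree $\T_Y$. The edges of $\T_Y$ at $yF_0$ are attached at the points $yu_i$ and $yv_i$ with $b_i\in\B_j$. By Lemma \ref{Lem: Alphabet}(1), two adjacent edges of $\T_Y$ determine $j$, $y$ and hence $Y$. In particular, distinct subtrees share at most one edge.

Let $p_Y:F\to Y$ send $g$ to the closest vertex of $\T_Y$ to $gF_0$. Let $\omega_Y$ be the translate of $\omega_j$ to $Y$, and put $\omega=\sum_Y\omega_Y\circ p_Y$. If three elements have distinct projections to $Y$, then $\T_Y$ contains two edges of their tripod at its center. This holds for at most three cosets $Y$. As the $\omega_Y$ are alternating, the sum has at most $3\binom{m+1}3$ non-zero terms on each simplex. So $\omega$ is a bounded cocycle. On $F(\B_j)$ every other projection takes at most two values, so $\omega$ restricts to $\omega_j$.
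\end{proof}

Proposition \ref{Prop: KeyProp} now reduces to the next statement. Indeed, choose non-trivial cocycles $\omega_j$ of norm one on the $F(\B_j)$. Extending the sequences $(a_j\omega_j)$ with $(a_j)\in\ell^\infty$ then embeds $\ell^\infty$ in $H^m_b(F;V_X)$.

\begin{proposition}\label{Prop: NonVanishing}
Let $\B$ be an infinite set, and let $X$ be a non-empty $F(\B)$-set such that \eqref{Equ: Spectral} holds for all large finite $B\subset\B$. Then $H^m_b(F(\B);V_X)\ne0$ for all $m\ge2$.
\end{proposition}

For the rest of the section we assume that $H^m_b(F(\B);V_X)=0$, and seek a contradiction. By the open mapping theorem, there is a constant $C$ with the following property, both for standard and for aligned cochains.
\begin{itemize}
\item[$(*)$] If $\psi$ is an $\ell^\infty(X)$-valued $m$-cochain and $\delta\psi$ takes values in the constants, then $\psi=\bar\psi+\delta\eta$, where $\bar\psi$ is real-valued and $\|\bar\psi\|,\|\eta\|\le C\|\psi\|$.
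\end{itemize}
We view $\ell^\infty(X)$-valued cochains as functions on \textit{lifted simplices}, that is, on $F(\B)$-orbits of tuples $(x;g_0,\dots,g_k)$. Let $p$ be the chain map which forgets $x$.

\subsection{Dense subgraphs are small}
For finite $B\subset\B$, let $\mathsf X_B$ be the Schreier graph, with an edge from $x$ to $x\cdot b$ for each $b\in B$.

\begin{definition}
A \textit{$(d,L)$-web over $B$} is a non-empty finite graph together with a graph map to $\mathsf X_B$ which is injective on edges, and a spanning forest. We call the components of the forest \textit{clusters} and the remaining edges \textit{links}. We require that each cluster has at most $L$ vertices, and that there are at least $d$ times as many links as clusters.
\end{definition}

\begin{lemma}\label{Lem: Small}
There are integers $d,R,K\ge1$ such that, for all $L$ and $B$, every $(d,L)$-web over $B$ has at most $K(2|B|+1)^{4LR}$ links.
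\end{lemma}
\begin{proof}
Take $A$ and an $m$-cocycle $\omega$ from Corollary \ref{Cor: AllDegrees}(2). By Hahn--Banach, there is a finite chain $z=\sum z_\sigma\sigma$ of marked words with
\[
\omega(z)=1,\qquad\|\partial z\|\le\frac1{4C}.
\]
Let $R$ be the maximal length of its words and put $s=4|A|$. Implied constants below depend only on $A$, $z$ and $C$.

Consider a web with $N$ links, and let $Z$ be the graph obtained by contracting the clusters. Choose a base vertex in each cluster. Each edge of $Z$ then gives a path of length at most $2L$ between base vertices, and so each marked path in $Z$ gives a lifted simplex. This is compatible with faces. Let $P$ be the law of the stationary simple random walk on $Z$. It is reversible, and each step is uniform among the $2N$ oriented links.

\smallskip
\textit{A random cocycle.} Color the oriented links by $\kappa(e)\in A^{\pm1}\times\{0,1\}$, where reversing $e$ inverts the first coordinate. Choose the colors uniformly and independently for distinct links. Assign $a\in F(A)$ to the image in $\mathsf X_B$ of each link of color $(a,0)$. Assign the identity to all other edges of the Schreier graph of $F(\B)$. This is well defined because the web is injective on edges. Multiplying along paths and evaluating $\omega$, we obtain an $\ell^\infty(X)$-valued cocycle $\psi$ with $\|\psi\|\le1$.

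\smallskip
\textit{Two lifts of $z$.} For a word $w=w_1\cdots w_\ell$ over $A$ with $\ell\le R$, and $j\in\{0,1\}$, define a measure on paths $\gamma=e_1\cdots e_\ell$ in $Z$ by
\[
\mu_{w,j}(\gamma)=P(\gamma)\prod_{i=1}^\ell s\,\mathbf 1[\kappa(e_i)=(w_i,j)] .
\]
Let $z_j$ be the chain obtained from $z$ by replacing each marked word $\sigma$, with underlying word $w$, by the $\mu_{w,j}$-weighted sum of the correspondingly marked paths.

Let $n_c(v)$ be the number of oriented links of color $c$ starting at the vertex $v$ of $Z$, and put
\[
\Delta=\sum_v\frac{\deg v}{2N}\sum_c\Bigl|\frac{s\,n_c(v)}{\deg v}-1\Bigr| ,
\]
where isolated vertices are omitted. The mean of $n_c(v)$ is $\deg v/s$, and its variance is at most $\deg v/s$. By Cauchy--Schwarz and the density of the web, $\E\Delta=O(d^{-1/2})$.

Summing $\mu_{w,j}$ over the last step gives the measure of the shorter word, multiplied by $s\,n_c(v)/\deg v$ at the endpoint $v$. The error has norm at most $s^R\Delta$. By reversibility the same holds for the first step. So the marginal of $\mu_{w,j}$ on any subword $w'$ is within $O(\Delta)$ of $\mu_{w',j}$, and its total mass is $1+O(\Delta)$. Consequently
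\begin{equation}\label{Equ: TwoLifts}
\psi(z_0)=1+O(\Delta),\qquad\psi(z_1)=0,\qquad\|\partial z_j\|\le\|\partial z\|+O(\Delta).
\end{equation}
The middle equality holds because links of color $(a,1)$ were assigned the identity.

\smallskip
\textit{The two lifts read almost the same words.} Sort the paths of length $\ell$ by the sequence of elements of $F(B)$ read along their steps. There are at most $(2|B|+1)^{2LR}$ classes. For a class $\mathcal C$, the variable $\mu_{w,0}(\mathcal C)-\mu_{w,1}(\mathcal C)$ has mean zero by symmetry. A given link is used with $P$-probability at most $R/N$, so recoloring it changes this variable by $O(1/N)$. By the Efron--Stein inequality, the variance is $O(1/N)$. Hence
\[
\E\|p(z_0-z_1)\|=O\bigl((2|B|+1)^{2LR}N^{-1/2}\bigr).
\]

Now apply $(*)$ to $\psi$ and evaluate on $z_0-z_1$. By \eqref{Equ: TwoLifts}, every coloring satisfies
\[
1\le C\|p(z_0-z_1)\|+2C\|\partial z\|+O(\Delta).
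\]
Taking expectations gives $\frac12\le O\bigl((2|B|+1)^{2LR}N^{-1/2}\bigr)+O(d^{-1/2})$. Choosing $d$ so that the last term is at most $\frac14$ proves the lemma.
\end{proof}

\subsection{Dense subgraphs exist}
Now take $A'$ and an $(m+1)$-cocycle $\omega'$ from Corollary \ref{Cor: AllDegrees}(2). Let $\mathsf L_D$ be the directed graph with vertices $0,\dots,D$ and one edge from $i$ to $i+1$ for each letter of $A'$.

Let $\mathsf G\to\mathsf L_D$ be a finite covering, and let $\theta$ be an injective labelling of the edges of $\mathsf G$ by $\B$. Define a covering $\mathsf Y_\theta$ of $\mathsf G$ with vertices $(v,x)$, $x\in X$. Over an edge $e$ from $v$ to $v'$, it has an edge from $(v,x)$ to $(v',x\cdot\theta(e))$. The projection of $\mathsf Y_\theta$ to the Schreier graph is injective on edges. Directed paths in all these graphs spell words over $A'$ of length at most $D$, so $\omega'$ is defined on their marked paths.

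\begin{lemma}\label{Lem: Dense}
There are integers $D,q\ge1$ such that, for all $\mathsf G$ and $\theta$, the graph $\mathsf Y_\theta$ has a finite connected subgraph with $v$ vertices and more than $(1+1/q)(v-1)$ edges.
\end{lemma}
\begin{proof}
For large $D$, the cocycle $\omega'$ has no primitive of norm at most $2C$ on marked paths of $\mathsf L_D$. Otherwise, averaging over the starting vertex and passing to a limit in $D$ would give a bounded primitive on marked words. Fix such a $D$. Averaging over sheets shows that there is no such primitive on $\mathsf G$ either. Put $q=(m+3)D^2$, and suppose that the conclusion fails for some $\mathsf Y=\mathsf Y_\theta$.

\smallskip
\textit{A primitive on $\mathsf Y$.} Replace each edge of $\mathsf Y$ by $q$ parallel edges. Every finite subgraph with $v$ vertices now has at most $(q+1)(v-1)$ edges. By Nash-Williams' theorem \cite{NW64} and compactness, this multigraph is a union of $q+1$ edge-disjoint forests. So $\mathsf Y$ has forests $\mathsf Y_0,\dots,\mathsf Y_q$ such that each edge is missing from exactly one of them.

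Map each tree of $\mathsf Y_i$ to $F(A')$ by reading the letters from a chosen root. Coning to the root gives a primitive $\psi_i$ of $\omega'$, of norm at most one, on the marked paths contained in $\mathsf Y_i$. Extend $\psi_i$ by zero, and let $\psi'$ be the average of the $\psi_i$. A directed path lies in all but at most $D$ of the forests. Hence
\[
\|\omega'-\delta\psi'\|\le\frac{(m+3)D}{q+1}\le\frac1D .
\]
Writing marks as integer positions along the path and discarding degenerate terms, put
\[
h(l_0,\dots,l_k)=-\sum_{l_0\le l<l_1}(l,l+1,l_1,\dots,l_k).
\]
Then $\|h\|\le D$, and a telescoping sum gives $\partial h+h\partial=\mathrm{id}$ in dimensions at least two. So $\psi=\psi'+(\omega'-\delta\psi')\circ h$ is a primitive of $\omega'$ on $\mathsf Y$ with $\|\psi\|\le2$.

\smallskip
\textit{Extension to $F(\B)$.} A \textit{run} is a non-trivial directed segment of the Cayley tree of $F(\B)$ which reads the $\theta$-label of a directed path of $\mathsf G$. Since $\theta$ is injective, this path is unique, and distinct maximal runs in a geodesic segment share no edge. A run starting at $g$ and a point $x\in X$ determine a lift of the path to $\mathsf Y$, starting over $x\cdot g$. So $\psi$ is an equivariant $\ell^\infty(X)$-valued function on marked runs, and $\omega'$ is a real-valued one. We extend both alternatingly.

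For an aligned simplex $\sigma$ of dimension at least two and a cochain $\chi$ on marked runs, put
\[
\tilde\chi(\sigma)=\sum_J\chi(p_J\sigma),
\]
where $J$ ranges over the maximal runs in the hull and $p_J$ is the closest point projection. A non-zero term requires all inner vertices of $\sigma$ to be interior to $J$. So there is at most one such term, and $\|\tilde\chi\|\le\|\chi\|$. The maximal runs in the hull of a face are the non-trivial intersections of that hull with the $J$'s. Hence $\chi\mapsto\tilde\chi$ commutes with $\delta$.

Thus $\delta\tilde\psi=\tilde\omega'$ is real-valued. By $(*)$, the cocycle $\tilde\omega'$ has a real primitive of norm at most $2C$. On runs this is a primitive of $\omega'$ on $\mathsf G$, contrary to the choice of $D$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop: NonVanishing}}
All degrees in $\mathsf Y_\theta$ are at most $r=2|A'|$. We use the following elementary fact. A finite connected graph with degrees at most $r$ and at least $k$ vertices can be partitioned into subtrees with between $k$ and $(r+1)k$ vertices. To see this, root a spanning tree, repeatedly cut off a minimal branch with at least $k$ vertices, and add what remains to the last piece.

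With $d,R,K$ from Lemma \ref{Lem: Small} and $D,q$ from Lemma \ref{Lem: Dense}, set in this order
\[
k=4qd,\quad L=(r+1)k,\quad c=4LR+1,\quad\ell_0=8c+1,\quad k'=4qLr^{\ell_0+1}.
\]
By residual finiteness, fix a finite covering $\mathsf G$ of $\mathsf L_D$ with girth greater than $(r+1)k'$. Only now do we choose a finite set $B\subset\B$, which will be very large.

\smallskip
\textit{A small set meeting every web.} By Lemma \ref{Lem: Small}, there is a $(d,L)$-web over $B$ with the maximal number of links. Let $X_0\subset X$ be the image of its vertex set, or the empty set if there are no webs. Then $|X_0|\le|B|^c$ for large $B$. Every $(d,L)$-web over $B$ meets $X_0$, since otherwise the disjoint union of the two webs would have more links.

\smallskip
\textit{A random labelling.} Label the edges of $\mathsf G$ independently and uniformly by $B$. Let $\gamma$ be a non-backtracking path in $\mathsf G$ of length $\ell$, where $\ell_0\le\ell\le(r+1)k'$. Its edges are distinct. So the probability that $x\cdot\theta(\gamma)=y$ is a matrix entry of a product of $\ell$ factors $M_B$ or $M_B^*$. By \eqref{Equ: Spectral},
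\[
\Pr\bigl(X_0\cdot\theta(\gamma)\cap X_0\ne\emptyset\bigr)\le|X_0|^2\|M_B\|^\ell\le2^\ell|B|^{-1/4}.
\]
The number of such paths does not depend on $B$. So for large $B$ there is an injective labelling $\theta$ for which none of these events occurs. Call a vertex $(v,x)$ of $\mathsf Y_\theta$ \textit{bad} if $x\in X_0$.

\smallskip
\textit{A web avoiding $X_0$.} Let $\mathsf Y'\subset\mathsf Y_\theta$ be the subgraph from Lemma \ref{Lem: Dense}, with $v$ vertices. Its first Betti number is greater than $(v-1)/q$. In particular it contains a cycle, so $v>k'\ge k$ and the Betti number is at least $v/(2q)$.

First partition $\mathsf Y'$ into subtrees with between $k'$ and $(r+1)k'$ vertices. In each of them, any two bad vertices are at distance less than $\ell_0$, so there are at most $r^{\ell_0}$ bad vertices. Thus $\mathsf Y'$ has at most $vr^{\ell_0}/k'$ bad vertices.

Next partition $\mathsf Y'$ afresh into clusters with between $k$ and $L$ vertices. There are at most $v/k$ clusters and at least $v/(2q)$ links. Delete every cluster containing a bad vertex, together with the links at it. This removes at most
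\[
rL\cdot\frac{vr^{\ell_0}}{k'}=\frac v{4q}
\]
links. At least $v/(4q)=d\cdot v/k$ links remain. What is left is a $(d,L)$-web over $B$ which avoids $X_0$. This contradiction proves Proposition \ref{Prop: NonVanishing}, and with it Proposition \ref{Prop: KeyProp}. \qed

\section{The proof of Theorem \ref{MainThm}}\label{Sec: Main}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Quotients by finite normal subgroups do not change real bounded cohomology. The group $G/K(G)$ is acylindrically hyperbolic and has no non-trivial finite normal subgroup \cite[Lemma 5.10]{Hul16}. By \eqref{Equ: LES}, we may therefore assume that $K(G)=1$.

Put $X=\bigsqcup_iG/H_i$ and $m=n-1\ge2$. By hypothesis $G$ fixes no point of $X$. By \eqref{Equ: Dim} and Theorem \ref{Thm: FPS}, it suffices to find a Schottky subgroup $F$ with $\dim H^m_b(F;V_X)\ge\cont$.

\smallskip
\textit{Case 1: some non-abelian subgroup $L$ of a Schottky group fixes two points $x\ne y$.} By Lemma \ref{Lem: Schottky}, $L$ contains a Schottky subgroup $F$ of the rank given by Corollary \ref{Cor: AllDegrees}(1) for degree $m$. The $F$-maps $\R\to V_X$, $1\mapsto\mathbf 1_x$, and $V_X\to\R$, $f\mapsto f(x)-f(y)$, compose to the identity. So $H^m_b(F)$ embeds in $H^m_b(F;V_X)$, and we are done.

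\smallskip
\textit{Case 2: there is no such subgroup.} By Proposition \ref{Prop: KeyProp}, we only need a Schottky subgroup $F_0*\langle t\rangle$ in which $F_0$ is non-abelian and fixes no point. Since $G$ is rich, it contains a Schottky subgroup $L*\langle t\rangle$ with $L$ of rank two. If $L$ fixes no point, we are done.

Otherwise $L$ fixes a unique point $x$. Choose $g\in G$ with $gx\ne x$. Lemma \ref{Lem: Schottky} gives a Schottky subgroup with basis $f_1,f_2,f_3,f_4$, where $f_1,f_2,f_4\in L$ and $f_3\in LgL$. The only fixed point of $\langle f_1,f_2\rangle$ is $x$, and $f_3x\ne x$. So we can take $F_0=\langle f_1,f_2,f_3\rangle$ and $t=f_4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MainCor}]
Let $H=\varphi(\Gamma)$, so that $\varphi^*$ factors through $H^*_b(H)$. Then $H^3_b(G)\to H^3_b(H)$ is injective. The map $H^2_b(H)\to H^2_b(\Gamma)$ is injective \cite{Bou95}, so $H^2_b(G)\to H^2_b(H)$ is surjective. By \eqref{Equ: LES} we have $H^3_b(G,H)=0$, and Theorem \ref{MainThm} gives $H=G$.

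Suppose now that $\Gamma$ is acylindrically hyperbolic with $K(\Gamma)=1$, and that $\ker\varphi\ne1$. Then $\ker\varphi$ is rich, so it contains a Schottky subgroup $F$ of $\Gamma$. By Theorem \ref{Thm: FPS}, some class in $H^2_b(\Gamma)$ is non-zero on $F$. This class is not in the image of $\varphi^*$, a contradiction.
\end{proof}

\section{Volume classes and normal subgroups}\label{Sec: Normal}

\subsection{Volume classes over non-amenable sets}
We use weighted volume classes of a fibered $3$-manifold, as introduced by Soma \cite{Som97b} and developed in \cite{FFPS19}. That a positive Cheeger constant makes the volume class vanish was shown by Kim and Kim \cite{KK15}. The point here is to arrange a uniform isoperimetric inequality along the whole infinite cyclic cover.

\begin{proposition}\label{Prop: Volume}
Let $X$ be a non-empty $G$-set with no invariant mean. Then there are a free group $F$ of finite rank and a homomorphism $F\to G$ such that $\dim\K^3(F,X)\ge\cont$.
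\end{proposition}
\begin{proof}
Let $\Gamma$ be the figure-eight knot group. It is a semidirect product $F_2\rtimes\langle t\rangle$, with projection $\tau:\Gamma\to\Z$. It preserves a tessellation of $\mathbb H^3$ by regular ideal tetrahedra, and acts freely on them with two orbits \cite{Thu79}.

\smallskip
\textit{The group $F$.} By compactness, some finitely generated subgroup $G_0\le G$ has no invariant mean on $X$. Since $\Gamma$ is large \cite{CLR97}, a normal subgroup $\Gamma'$ of finite index surjects onto $G_0$. Put $F=F_2\cap\Gamma'$, which is normal in $\Gamma$, and let $S$ be a basis of $F$. As $\Gamma'/F$ is cyclic, $F$ has no invariant mean on $X$. By Reiter's criterion, for each $\gamma\in\Gamma$ there is a constant $C$ with
\[
\|\nu\|_1\le C\sum_{s\in S}\|\gamma s\gamma^{-1}\nu-\nu\|_1\qquad\text{for all }\nu\in\ell^1(X).
\]
Since $\Gamma'$ acts isometrically on $\ell^1(X)$, the best constant depends only on the coset $\Gamma'\gamma$. So one constant $C$ works for all $\gamma$. By Hahn--Banach, there are $u_{s,\gamma}\in\ell^\infty(X)$ of norm at most $C$ with
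\begin{equation}\label{Equ: Ponzi}
\mathbf 1_X=\sum_{s\in S}\bigl(\gamma s^{-1}\gamma^{-1}u_{s,\gamma}-u_{s,\gamma}\bigr).
\end{equation}

\smallskip
\textit{The classes.} Let $\Omega$ be the set of cusps. Its stabilizers are amenable, so bounded alternating cochains on $\Omega$ compute the bounded cohomology of $F$ with dual coefficients \cite[Chapter 4]{Fri17}. Let $Z$ be the sum of two positively oriented tetrahedra representing the two orbits. Choose a $3$-form $\beta$ of integral one, compactly supported in the interior of one of them. For $s\in S$, choose a compactly supported $2$-form $\alpha_s$ with $d\alpha_s=s_*\beta-\beta$. For ideal simplices $\sigma$ of dimension three and $\sigma'$ of dimension two, put
\[
c_\gamma(\sigma)=\int_\sigma\gamma_*\beta,\qquad b_{s,\gamma}(\sigma')=\int_{\sigma'}\gamma_*\alpha_s .
\]
Ideal simplices have bounded volume and area, and the translates of each support overlap boundedly. So $\sum_\gamma|c_\gamma|$ and $\sum_\gamma|b_{s,\gamma}|$ are bounded. By Stokes' theorem, $\delta c_\gamma=0$ and $c_{\gamma s}-c_\gamma=\delta b_{s,\gamma}$. For $\phi\in\ell^\infty(\Z)$, we obtain a bounded $F_2$-invariant cocycle
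\[
\omega_\phi=\sum_{\gamma\in\Gamma}\phi(\tau(\gamma))\,c_\gamma .
\]

\smallskip
\textit{They vanish over $X$.} For $\gamma$ in a transversal of $F\backslash\Gamma$ and $g\in F$, put $u_s(g\gamma)=\phi(\tau(\gamma))\,gu_{s,\gamma}$. The functions $u_s:\Gamma\to\ell^\infty(X)$ are bounded and $F$-equivariant. By \eqref{Equ: Ponzi},
\[
\sum_s\bigl(u_s(\gamma s^{-1})-u_s(\gamma)\bigr)=\phi(\tau(\gamma))\mathbf 1_X\qquad\text{for all }\gamma\in\Gamma .
\]
Therefore
\[
\omega_\phi\mathbf 1_X=\sum_{s,\gamma}(c_{\gamma s}-c_\gamma)\,u_s(\gamma)=\delta\sum_{s,\gamma}b_{s,\gamma}\,u_s(\gamma).
\]
The last cochain is bounded and $F$-equivariant, so $[\omega_\phi]\in\K^3(F,X)$.

\smallskip
\textit{They are independent.} Suppose that $[\omega_\phi]=0$ in $H^3_b(F)$. Averaging over $F_2/F$, we get a bounded $F_2$-invariant primitive $\eta$ on $\Omega$. The faces of $Z$ are paired by $\Gamma$, so $\partial Z$ is a finite sum of terms $\gamma\sigma'-\sigma'$. As $\eta(t^j\gamma\sigma')=\eta(t^{j+\tau(\gamma)}\sigma')$, the sums
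\[
\sum_{j=0}^{k-1}\eta(t^j\partial Z)=\sum_{j=0}^{k-1}\omega_\phi(t^jZ)=\sum_{j=0}^{k-1}\phi(j)
\]
telescope and are bounded in $k$. No non-trivial linear combination of the functions $(1+|j|)^{-a}$, $0<a<1$, has bounded partial sums. So these functions give $\cont$ independent classes.
\end{proof}

\subsection{Proof of Theorem \ref{NormalThm}}
If $H$ is co-amenable, restriction is injective \cite{MP03}. If $H$ is finite, it is not co-amenable, and the kernel is all of $H^n_b(G)$. This has dimension at least $\cont$ by Theorem \ref{MainThm}.

So assume that $H$ is not co-amenable and contains an infinite normal subgroup $N$ of $G$. Passing to $G/K(G)$ preserves these properties, so we may assume that $K(G)=1$. Put $X=G/H$, on which $N$ acts trivially.

Apply Proposition \ref{Prop: Volume}, followed by $n-3$ applications of Corollary \ref{Cor: AllDegrees}(3). We obtain a free group $F'$ with basis $a_1,\dots,a_r$ and a homomorphism $\varphi:F'\to G$ such that $\dim\K^n(F',X)\ge\cont$. Since $N$ is rich, Lemma \ref{Lem: Schottky} gives a Schottky subgroup $F$ with basis $f_i\in N\varphi(a_i)N$. The isomorphism $a_i\mapsto f_i$ respects the actions on $X$, so $\dim\K^n(F,X)\ge\cont$. By Corollary \ref{Cor: KernelExt}, the same holds for $\K^n(G,X)$, which is the kernel of restriction to $H$. \qed

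\subsection{Degree two}

\begin{proof}[Proof of Proposition \ref{Prop: DegreeTwo}]
Since $H^1_b$ always vanishes, the second relative group is the kernel of restriction on $H^2_b$.

Write $F_3=\langle a,b,t\rangle$ and, following the idea of \cite{MP03}, put $H=\langle t^jat^{-j},\,t^jbt^{-j}:j\ge0\rangle$. The cosets $t^{-j}H$, $j\ge0$, are fixed by $a$ and $b$ and shifted by $t$. So $H$ is co-amenable, and $H^2_b(F_3,H)=0$. Every prefix of an element of $H$ has non-negative exponent sum in $t$. Hence $t^{-\infty}$ is not in the limit set of $H$.

Let $N$ be the kernel of an epimorphism from $F_3$ to $Q=F_2\wr\Z$. The group $Q$ is non-amenable and has $H^2_b(Q)=0$ \cite{Mon22}. The sequence $H^2_b(Q)\to H^2_b(F_3)\to H^2_b(N)$ is exact \cite{Bou95}, so $H^2_b(F_3,N)=0$.
\end{proof}

In the proof of Theorem \ref{MainThm}, Case 2 does not tell us whether the relative classes come from the kernel or from the cokernel of restriction. We therefore leave open whether the normality assumption in Theorem \ref{NormalThm} can be removed.

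\begin{question}
Let $G$ be acylindrically hyperbolic and $n\ge3$. If $H^n_b(G;\R)\to H^n_b(H;\R)$ is injective, must $H$ be co-amenable in $G$?
\end{question}

\end{document}
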